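# Stability of topological quantum memories in arbitrary environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a topological stabilizer code continues to protect its logical qubits when it is weakly and locally coupled to an arbitrary quantum environment. The environment may be gapless, strongly interacting, nonlocal and of any finite size, and no Markov approximation is made. The allowed coupling strength is a constant, independent of the environment and of the linear size $L$ of the code. In the ground state of the coupled system, logical information survives for a time $\exp[\Omega(L)]$, so topological protection does not require a spectral gap. For the four-dimensional toric code the same holds in thermal equilibrium below a fixed temperature. In particular, its self-correction is stable under generic local perturbations of the Hamiltonian. The proof rests on a local gap: holding a set of checks in the violated state costs a free energy proportional to their number, whatever the environment does.

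## 1 Introduction

A ferromagnet can hold a classical bit for years. During that time it exchanges energy with phonons, conduction electrons and impurities, and we trust the bit without knowing the Hamiltonian of any of them. Kitaev proposed that topologically ordered matter could hold a qubit in a similarly passive way [1].

Two bodies of rigorous work support this proposal. The first allows the Hamiltonian to be perturbed, but requires the whole system to be gapped. The second allows a heat bath, but keeps the Hamiltonian exactly solvable and replaces the bath by a master equation. A real device satisfies neither set of assumptions. This paper removes both idealizations for stabilizer codes.

### 1.1 Topological order and the spectral gap

The ground state degeneracy of the toric code survives weak local perturbations, up to a splitting that vanishes rapidly with system size [2, 3]. This theorem has been extended to frustration-free models [4, 5] and to quantum low-density parity-check codes [6, 7]. All of these proofs start from a Hamiltonian with a spectral gap.

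The gap is lost as soon as the code touches a metal, a critical magnet or any other gapless system. Bonderson and Nayak argued that topological protection can nevertheless persist in the presence of gapless degrees of freedom [8]. To our knowledge, there has been no proof for a general environment at a coupling strength independent of the size of the code.

### 1.2 Self-correction at positive temperature

The excitations of the four-dimensional toric code are loops, and a logical error requires a loop of length of order $L$ [9]. Alicki and Horodecki *et al.* turned this barrier into an exponential lower bound on the memory time [10]; see also [11, 12]. Their argument uses the unperturbed Hamiltonian and the Davies weak-coupling limit.

Perturbations are difficult because their total norm, of order $\epsilon L^4$, is much larger than the barrier. Bottleneck arguments handle them when the barrier is itself extensive [13]. More recently, Yin and Lucas treated subextensive barriers in magnets, for perturbations that respect the broken symmetry [14]. They named the four-dimensional toric code as a target for future work. A generic perturbation of that code respects none of its symmetries.

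### 1.3 Local gaps and syndromes

Our starting point is the theory of metastability of Yin, Surace and Lucas [15]. They showed that a *local* gap, meaning an energy cost for local excitations, can do the work of a spectral gap. In their study of the false vacuum they also sorted operators by syndrome, and used the fact that a process violating many checks pays a proportionally large energy.

We use both ideas, with two changes. The environment has no local gap, so only the violation of checks can be assigned a cost. Also, distant couplings to a common environment need not commute, which rules out the local Schrieffer–Wolff transformations of [15]. We work in imaginary time instead.

### 1.4 Summary of our results

Section 2 defines the model and a fixed decoder, which does not depend on the perturbation or the environment.

Theorem 5 in Section 3 establishes the local gap. Holding a set $s$ of checks in the violated state raises the free energy of code and environment together by at least $\frac34|s|$.

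Theorem 6 in Section 4 deduces that syndromes near a decoding failure are exponentially rare in equilibrium. Corollary 7 converts this into a memory time under the exact joint dynamics, and Corollary 8 treats Markovian baths. Section 5 applies these results to toric codes in two and four dimensions.

The two theorems are proved in the appendices.

## 2 Defining a memory in an environment

### 2.1 Formal preliminaries: sites, checks and syndromes

The sites form the torus $\Lambda=(\mathbb Z/L\mathbb Z)^D$ with the maximum metric. A set of sites is *connected* if any two of its points are joined within it by steps of length at most 2. Each site carries a bounded number of qubits.

The code is defined by commuting Hermitian Pauli operators $g_f$, called *checks*, whose common $+1$ eigenspace has dimension $2^k$. Each check has an *anchor* site and is supported within distance 1 of it. Each site anchors a bounded number of checks. Any finite-range code takes this form after sites are grouped. Two checks are *neighbors* if their anchors are within distance 2, and a set of checks is connected if its set of anchors is. The code Hamiltonian is

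$$H_0=\sum_f n_f,\qquad n_f=\tfrac12(1-g_f). \tag{1}$$

For Pauli operators $E,E'$, let $\langle E,E'\rangle=\pm1$ be their commutation sign. Let $\sigma(E)$ be the set of checks that anticommute with $E$, and call such a set a *syndrome*. Sets of checks are added modulo 2. Let $P_s$ project onto the states in which exactly the checks in $s$ are violated. Then $EP_sE^\dagger=P_{s+\sigma(E)}$. The rank of $P_s$ is $2^k$ if $s$ is a syndrome, and zero otherwise.

**Definition 1.** The code has *topological order up to scale $\ell$*, with constant $\kappa\ge1$, if the following holds for $1\le r\le\ell$. Every Pauli operator with empty syndrome supported in a ball of radius $r$ is, up to a phase, a product of checks anchored in the concentric ball of radius $\kappa r$.

This is the stabilizer form of the conditions in [2], and we assume it throughout. We put

$$\ell_1=\frac{\ell}{\kappa+2},\qquad \ell_2=\frac{\ell_1}{6\cdot3^D},$$

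and take $\ell$ large enough that $\ell_2\ge3^D$. If $K$ is connected and $|K|<\ell_1$, its $\kappa|K|$-neighborhood lies in a ball of radius $(\kappa+2)|K|<\ell$.

**Definition 2.** A set $s$ of checks is *neutral in* a connected set $K$ if its anchors lie in $K$ and $s=\sigma(E)$ for a Pauli operator $E$ supported within distance $\kappa|K|$ of $K$. The code is *loop-like* if every connected component of every syndrome is neutral in its own set of anchors, whenever that set has fewer than $\ell_1$ sites.

A *constant* depends only on $D$, $\kappa$ and the bounds on the numbers of qubits and checks per site. The letter $C$ denotes constants that may change from line to line.

### 2.2 The environment

The environment is any finite-dimensional quantum system, with any Hamiltonian $H_{\rm env}$. The joint Hamiltonian is

$$H=H_0+H_{\rm env}+V,\qquad V=\sum_p p\otimes B_p,\qquad \|B_p\|\le\epsilon. \tag{2}$$

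Here $p$ runs over distinct Hermitian Pauli strings, each supported within distance 1 of an anchor site. The $B_p$ are arbitrary Hermitian operators on the environment. Thus $\|V\|\le C\epsilon|\Lambda|$. If the $B_p$ are numbers, $V$ is an ordinary local perturbation of the code.

We write $\mathcal Z=\operatorname{Tr}e^{-\beta H}$ and $\rho=e^{-\beta H}/\mathcal Z$.

### 2.3 Decoded logical operators

A set $K$ of sites *covers* $s$ if it contains all anchors of $s$ and, for each component $K'$ of $K$, the checks of $s$ anchored in $K'$ are neutral in $K'$. Every syndrome is covered by $\Lambda$. When components merge, the Pauli operators witnessing their neutrality can be multiplied. Therefore

$$K\text{ covers }s\ \text{ and }\ K'\text{ covers }s'\quad\Longrightarrow\quad K\cup K'\text{ covers }s+s'. \tag{3}$$

For each syndrome $s$, fix a cover $K_s$ of minimum size. Let $R(s)$ be the product of the Pauli operators witnessing the neutrality of its components, so that $\sigma(R(s))=s$. Decoding by neutral clusters is familiar from [16].

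Let $M$ be a Hermitian Pauli operator commuting with all checks. As in [10, 11], define its decoded version

$$\widetilde M=M\sum_s\langle M,R(s)\rangle P_s. \tag{4}$$

Measuring $\widetilde M$ amounts to reading the syndrome, applying the correction and measuring $M$. The operators $\widetilde M$ commute with every $P_s$ and multiply as the $M$ do. They therefore define $k$ qubits on the whole Hilbert space.

**Definition 3.** A syndrome $s$ is *stable* if $R(s+\sigma(p))\,p\,R(s)$ is a product of checks, up to a phase, for every Pauli operator $p$ supported in a connected set of at most $\ell_2$ sites. Let $\Pi$ be the sum of $P_s$ over stable syndromes.

**Proposition 4.** Let $O$ act on the code only within a connected set of at most $\ell_2$ sites, and arbitrarily on the environment. Then $[O,\widetilde M]\,\Pi=0$. In particular,

$$[H,\widetilde M]=[V,\widetilde M]\,(1-\Pi). \tag{5}$$

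*Proof.* By linearity it suffices to take $O=p$, a Pauli operator. Let $s$ be stable and $s'=s+\sigma(p)$. Since $M$ commutes with the checks, $\langle M,R(s')\rangle\langle M,p\rangle=\langle M,R(s)\rangle$. Hence

$$\widetilde MpP_s=\langle M,R(s')\rangle\langle M,p\rangle\,pMP_s=p\widetilde MP_s.$$

Equation (5) follows because $\widetilde M$ commutes with $H_0+H_{\rm env}$. ∎

## 3 A local gap without a global gap

For a set $s$ of checks, let $Q_s$ project onto the states in which the checks of $s$ are violated and all their neighbors outside $s$ are satisfied. The remaining checks are unconstrained. Let $H_s$ be the operator $Q_sHQ_s$ on the range of $Q_s$, and put

$$\mathcal Z_s=\operatorname{Tr}e^{-\beta H_s}.$$

The environment and the rest of the code are free to relax in $\mathcal Z_s$. Note that $\mathcal Z_\emptyset=\mathcal Z$.

Our bounds involve the quantity

$$\eta=\begin{cases}|\Lambda|\,e^{-c\ell}&\text{if the code is loop-like},\\[2pt] |\Lambda|\,\big(e^{-c\ell}+e^{-c\beta}\big)&\text{otherwise}.\end{cases} \tag{6}$$

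**Theorem 5.** There are constants $\epsilon_0,\beta_0,c>0$ with the following property. If $\epsilon\le\epsilon_0$, $\beta\ge\beta_0$ and $\eta\le1$, then for every environment and every set $s$ of checks,

$$\mathcal Z_s\le e^{-\frac34\beta|s|}\,\mathcal Z. \tag{7}$$

The proof is in Appendices A and B. We describe its idea here.

One might try to erase a syndrome $s=\sigma(E)$ by conjugating with $E$. For a toric code, $E$ is a long string or a large membrane. The conjugation changes $V$ everywhere on it, by an amount that can greatly exceed $|s|$. In an isolated system, a space-time cluster expansion shows that these changes cancel [3, 17, 18]. Such an expansion needs the weights of distant events to factorize, and a general environment destroys this property.

We replace factorization by three steps.

1. We expand in imaginary-time histories of the syndrome. When a few clusters of a history are specified, the sum over all the others can be done exactly. It gives an evolution by the operators $H_s$.
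2. Hölder's inequality bounds that evolution by the partition functions $\mathcal Z_s$. If a weak form of (7) holds, with $\frac12$ in place of $\frac34$, the specified clusters therefore have exponentially small weight.
3. The histories of $\mathcal Z_s$ differ from those of $\mathcal Z$ only through clusters that are large, carry a net charge, or come close enough to touch or braid with $s$. Step 2 controls these, and the result is (7) itself.

The weak form thus implies the strong form, and continuity removes the assumption.

This use of Hölder's inequality is related to chessboard estimates [19]. Bounding a few faults by their norms, while keeping the rest of a bath evolution exact, also appears in real-time fault tolerance [20].

## 4 Exponentially slow decay of logical information

The local gap makes unstable syndromes rare.

**Theorem 6.** With the constants of Theorem 5, if $\epsilon\le\epsilon_0$ and $\beta\ge\beta_0$, then for every environment

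$$\operatorname{Tr}\rho\,(1-\Pi)\le5\eta. \tag{8}$$

The proof is in Appendix C. Letting $\beta\to\infty$ gives the same bound for the uniform mixture of ground states, with $\eta_\infty=|\Lambda|e^{-c\ell}$ in place of $\eta$.

Write $\|A\|_\rho=(\operatorname{Tr}\rho A^\dagger A)^{1/2}$ and $A(t)=e^{itH}Ae^{-itH}$.

**Corollary 7.** Let $\epsilon\le\epsilon_0$ and $\beta_0\le\beta\le\infty$. Put $\theta=5\|V\|\,|t|\sqrt\eta$.

1. Every decoded logical operator satisfies $\|\widetilde M(t)-\widetilde M\|_\rho\le\theta$.
2. Start from $\rho$, overwrite one decoded qubit with a pure state $\phi$, and evolve with $H$ for a time $t$. The decoded qubit is then found in the state $\phi$ with probability at least $1-8\theta^2$.
3. The lowest $2^k$ eigenvalues of $H$, counted with multiplicity, lie within $7\|V\|\sqrt{\eta_\infty}$ of each other.

*Proof.* Time evolution preserves $\|\cdot\|_\rho$. By (5) and (8),

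$$\|\widetilde M(t)-\widetilde M\|_\rho\le|t|\,\|[H,\widetilde M]\|_\rho\le2\|V\|\,|t|\sqrt{5\eta}\le\theta.$$

For the second claim, overwriting has Kraus operators $A_j=|\phi\rangle\langle j|$, $j=0,1$, on the decoded qubit. Each is a combination of four decoded Pauli operators, with coefficients of modulus at most $\frac12$. Hence $\|A_j(t)-A_j\|_\rho\le2\theta$. The projector $Q=1-|\phi\rangle\langle\phi|$ annihilates $A_j$, so

$$Qe^{-itH}A_j=Qe^{-itH}\big(A_j-A_j(t)\big).$$

The failure probability is therefore at most $2(2\theta)^2$.

For the third claim, the bound $2\|V\|$ always holds, so assume $5\eta_\infty\le\frac12$. Some ground state $\psi$, of energy $\lambda$, has $\|(1-\Pi)\psi\|^2\le5\eta_\infty$. Since $\Pi$ commutes with $H-V$,

$$\langle\Pi\psi|(H-\lambda)|\Pi\psi\rangle=-\langle\psi|\Pi V(1-\Pi)|\psi\rangle\le\|V\|\sqrt{5\eta_\infty}.$$

So $\Pi H\Pi$, on the range of $\Pi$, has an eigenvalue at most $\lambda+2\|V\|\sqrt{5\eta_\infty}$. By (5), this operator commutes with every $\widetilde M$, so that eigenvalue has multiplicity at least $2^k$. The min-max principle gives the claim. ∎

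Theorem 6 also controls Markovian baths. For a noncommuting Hamiltonian, the known generators that fix the Gibbs state exactly are only quasi-local [21], so we allow a truncation error.

**Corollary 8.** Let $\epsilon\le\epsilon_0$ and $\beta\ge\beta_0$. Let $\mathcal L=i[H,\cdot]+\sum_{x\in\Lambda}\mathcal L_x$ be a Heisenberg-picture Lindblad generator for which $\rho$ is stationary, with $\|\mathcal L_x\|\le1$ in the norm induced by the operator norm. Suppose each $\mathcal L_x$ is within $\xi$ of a Lindblad generator whose Hamiltonian and jump operators act on the code in a single connected set of at most $\ell_2$ sites. Then for $t\ge0$,

$$\|e^{t\mathcal L}\widetilde M-\widetilde M\|_\rho\le C\,t\,|\Lambda|\,(\sqrt\eta+\xi).$$

*Proof.* The Kadison–Schwarz inequality and stationarity make $e^{t\mathcal L}$ a contraction for $\|\cdot\|_\rho$. It thus suffices to bound $\|\mathcal L\widetilde M\|_\rho$.

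Let $\mathcal L_x'$ be the approximating generator. Apply Proposition 4 to its Hamiltonian, to each jump operator $A$, and to $A^\dagger A$. This gives $\mathcal L_x'(\widetilde M)\Pi=0$. Hence $\|\mathcal L_x\widetilde M\|_\rho\le\xi+\sqrt{5\eta}$. The term $i[H,\widetilde M]$ was bounded in the previous proof. ∎

## 5 Examples

### 5.1 The toric code coupled to gapless matter

In two dimensions, the $Z$ part of a Pauli operator with empty syndrome is a cycle of the lattice. A cycle contained in a contractible box bounds a set of plaquettes in that box. The same holds for the $X$ part on the dual lattice. Definition 1 is therefore satisfied with $\kappa=4$ and $\ell=L/10$, for large $L$.

The environment could be a Fermi sea whose local densities couple to the qubits, a critical spin system or a quantum spin glass. In each case Corollary 7 gives a memory time $\exp[\Omega(L)]$ at zero temperature. At positive temperature it gives the Arrhenius bound

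$$t\gtrsim L^{-3}\exp\big[\Omega(\min(\beta,L))\big].$$

### 5.2 The four-dimensional toric code

Here the qubits lie on faces, and the checks lie on edges and cubes [9]. Definition 1 holds for the same reason and with the same parameters.

The violated edge checks of a syndrome form a 1-cycle, and the violated cube checks form a 1-cycle of the dual lattice. Every connected component of a syndrome inherits this property. A component with fewer than $\ell_1$ anchors lies in a contractible box and bounds a surface there. So the code is loop-like.

It follows that for all $\epsilon\le\epsilon_0$ and all $\beta\ge\beta_0$, the memory time is $\exp[\Omega(L)]$. This holds for every local perturbation and every environment of the form (2).

## 6 Conclusion

We have shown that weak local coupling to an equilibrium environment cannot destroy the protection offered by a topological stabilizer code. The coupled system may have no spectral gap, but its syndromes retain a local gap, and that is enough to conserve the logical operators.

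Three restrictions remain. First, the operators $B_p$ must be bounded, which excludes linear coupling to untruncated oscillators. Second, the proof uses the fact that Pauli operators commute up to signs, so it does not cover non-Abelian topological order. Third, the information is written into the equilibrium state of the coupled system. We make no claim about a quench from a bare code state, which injects an extensive energy.

## Appendix A: Imaginary-time histories

In Appendices A and B we replace $H_0$ by $JH_0$ with $J\ge1$. The quantities $H_s$ and $\mathcal Z_s$ refer to this Hamiltonian. All estimates are uniform in $J$.

### A.1 Histories and clusters

A *history* $h$ consists of a set of checks $S(0)$ and *insertions* $(p_j,t_j)$, with $0<t_1<\dots<t_n<\beta$ and $\sum_j\sigma(p_j)=\emptyset$. Put

$$S(t)=S(0)+\sum_{t_j\le t}\sigma(p_j),\qquad |h|=\int_0^\beta|S(t)|\,dt,\qquad n(h)=n.$$

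We regard time as a circle of length $\beta$. The symbol $\int dh$ denotes summation over $S(0)$, $n$ and the $p_j$, together with integration over the times.

The Dyson series in $V$ converges absolutely. It gives $\mathcal Z=\int dh\,w(h)$, where

$$w(h)=(-1)^n\,e^{-J|h|}\,c(h)\,e(h), \tag{A1}$$

$$c(h)=\operatorname{Tr}\big[p_n\cdots p_1P_{S(0)}\big],\qquad e(h)=\operatorname{Tr}\big[e^{-(\beta-t_n)H_{\rm env}}B_{p_n}\cdots B_{p_1}e^{-t_1H_{\rm env}}\big].$$

We have $|c(h)|\le2^k=c(\emptyset)$.

A *line* is a check together with a maximal arc of time during which it belongs to $S(t)$. Join each insertion to the lines that it starts or ends. Also join two lines if their checks are neighbors and their arcs overlap. The connected components of this graph are the *clusters* of $h$.

Each cluster $\gamma$ is itself a history, and we call its set of violated checks $s_\gamma(t)$ its *slice* at time $t$. Two clusters are *compatible* if their slices never contain equal or neighboring checks at the same time.

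Up to null sets, a history is the same as a finite family of pairwise compatible clusters, and $dh$ factorizes over them. For a family $\mathcal F$, functions of clusters are extended as follows: slices, $n$ and $|\cdot|$ are added, and weights are multiplied. For any weight $\varphi\ge0$,

$$\int d\mathcal F\prod_{\gamma\in\mathcal F}\varphi(\gamma)\le\exp\int d\gamma\,\varphi(\gamma). \tag{A2}$$

If $c(h)\ne0$, then $S(0)$ is a syndrome. Each $s_\gamma(0)$ is then a union of connected components of a syndrome. We consider only clusters with this property, since no others contribute.

### A.2 Counting clusters

Fix a constant $\tau\ge20$, let $\beta\ge\tau$, and cut the circle into $q=\lfloor\beta/\tau\rfloor$ equal intervals. Their length lies in $[\tau,2\tau)$. A *block* is a site together with an interval. Two blocks are adjacent if their sites are within distance 2 and their intervals are equal or consecutive.

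Let $A(\gamma)$ be the set of blocks met by the insertions and lines of $\gamma$, each placed at its anchor. This set is connected. Let $m(\gamma)=|A(\gamma)|$, and let $K(\gamma)$ be the projection of $A(\gamma)$ to $\Lambda$. The *activity* of a cluster is

$$a(\gamma)=\epsilon^{n(\gamma)}e^{-|\gamma|/2}.$$

We repeatedly use a standard count in graphs of bounded degree. Given a set $Y$ of vertices, at most $C^w$ sets of $w$ vertices contain $Y$ and have every component meeting $Y$. Indeed, exploring outward from $Y$ identifies such a set after $O(w)$ yes-or-no questions.

**Lemma 9.** For every $\delta>0$ there are $\tau\ge20$ and $\epsilon_0>0$ such that, for $\beta\ge\tau$, $\epsilon\le\epsilon_0$, every block $z$ and every $m\ge1$,

$$\int d\gamma\;a(\gamma)\,\mathbf 1\big[z\in A(\gamma),\ m(\gamma)=m\big]\le\delta^m. \tag{A3}$$

*Proof.* Take a block of $A(\gamma)$. Either an insertion of $\gamma$ occurs in its interval within distance 2, or a line runs through the entire block. Hence $m(\gamma)\le5^Dn(\gamma)+|\gamma|/\tau$, and

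$$a(\gamma)\le\big(\epsilon e^{5^D\tau/2}\big)^{n(\gamma)}e^{-\tau m(\gamma)/2}.$$

Fix the set $A(\gamma)$, of size $m$. The cluster is determined by its insertions and its slice at time 0. There are at most $C^m$ choices of slice. Summing and integrating over insertions in $A(\gamma)$ contributes at most $\exp\big(C\tau m\,\epsilon e^{5^D\tau/2}\big)$. This is at most $e^m$ if $\epsilon$ is small in terms of $\tau$.

There are at most $C^m$ choices of $A(\gamma)$. The integral is therefore at most $(Ce^{-\tau/2})^m$, and we take $\tau$ large. ∎

We fix $\delta\le e^{-3}$ small enough for the finitely many uses below, none of which involves $\tau$ or $\epsilon$. This determines $\tau$ and $\epsilon_0$. We set

$$\beta_0=\tau,\qquad c=\min\Big(\frac1{\kappa+2},\frac1{2\tau}\Big).$$

Call $\gamma$ *charged* if $s_\gamma(0)$ is not neutral in $K(\gamma)$, and *large* if $|K(\gamma)|\ge\ell_1$. Call it *bad* if it is charged or large, and *good* otherwise.

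The *lifetime* of a cluster is the set of times occupied by its lines and insertions. It is a closed arc or the whole circle. If it is a proper arc, every slice is the syndrome of a product of insertions of $\gamma$, so $\gamma$ is not charged.

A charged cluster therefore meets the first interval and has $m(\gamma)\ge q\ge c\beta$. In a loop-like code, a charged cluster must also be large, so that $m(\gamma)\ge\ell_1\ge c\ell$. Lemma 9 now gives

$$\int_{\rm charged}d\gamma\;a\,e^{m}\le\eta,\qquad b:=\int_{\rm bad}d\gamma\;a\,e^{m}\le(q+1)\eta. \tag{A4}$$

### A.3 Summing over unspecified clusters

The next lemma is our only estimate on the environment. It assumes the weak local gap

$$\mathcal Z_s\le e^{-\beta|s|/2}\mathcal Z\qquad\text{for every set }s\text{ of checks}. \tag{A5}$$

We allow extra environment operators $O_1,\dots,O_r$ to be placed at fixed times in the trace $e(h)$. The resulting weight is denoted $w_O(h)$.

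**Lemma 10.** Assume (A5). Let $\mathcal F$ be a compatible family, $\Gamma$ a set of syndromes, and $\chi$ a bounded measurable function on clusters. Then

$$\Bigg|\int_{h\supset\mathcal F}d(h\setminus\mathcal F)\;w_O(h)\,\mathbf 1[S(0)\in\Gamma]\prod_{\gamma\in h\setminus\mathcal F}\chi(\gamma)\Bigg|\le\mathcal Z\,a(\mathcal F)\prod_i\|O_i\|\;\exp\int d\gamma\,a\,|\chi-1|. \tag{A6}$$

*Proof.* First let $\chi=1$. A history contains the clusters of $\mathcal F$ exactly when two conditions hold:

- it contains their insertions;
- at every time, the checks in $s_{\mathcal F}(t)$ are violated and their other neighbors are satisfied.

The second condition is imposed by the projector $Q_{s_{\mathcal F}(t)}$, which commutes with $JH_0+H_{\rm env}$.

Cut the circle at time 0, at the insertions of $\mathcal F$, and at the times of the $O_i$. On the $j$th piece, of length $\tau_j$, the slice $s_{\mathcal F}(t)$ has a constant value $s_j$. Summing over all other insertions in that piece gives the Dyson series of $e^{-\tau_jH_{s_j}}$, extended by zero outside the range of $Q_{s_j}$.

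The integral is therefore the trace of a product of these exponentials. They are separated by the operators $-p\otimes B_p$ of $\mathcal F$, the $O_i$, and the projector $\sum_{s\in\Gamma}P_s$.

Hölder's inequality for Schatten norms [22] states that $|\operatorname{Tr}X_1\cdots X_N|\le\prod_j\|X_j\|_{r_j}$ whenever $\sum_j1/r_j=1$. We use $r_j=\beta/\tau_j$ for the exponentials and the operator norm for the other factors. By (A5), the trace is at most

$$\epsilon^{n(\mathcal F)}\prod_i\|O_i\|\prod_j\mathcal Z_{s_j}^{\tau_j/\beta}\le\mathcal Z\,a(\mathcal F)\prod_i\|O_i\|.$$

For general $\chi$, expand

$$\prod_{\gamma\in h\setminus\mathcal F}\chi(\gamma)=\sum_{\mathcal F'\subset h\setminus\mathcal F}\ \prod_{\gamma\in\mathcal F'}(\chi(\gamma)-1).$$

Apply the bound just proved to $\mathcal F\cup\mathcal F'$, and integrate over $\mathcal F'$ using (A2). ∎

### A.4 Removing good clusters

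The factor $e(h)$ does not factorize over clusters. The factor $c(h)$ does, up to signs that record braiding.

**Lemma 11.** Let $\mathcal B$ be a compatible family. There are signs $\chi_{\mathcal B}(\gamma)=\pm1$, defined for good clusters $\gamma$ compatible with $\mathcal B$, such that

$$c(\mathcal B\cup\mathcal G)=2^{-k}\,c(\mathcal B)\,c(\mathcal G)\prod_{\gamma\in\mathcal G}\chi_{\mathcal B}(\gamma) \tag{A7}$$

for every compatible family $\mathcal G$ of such clusters. Moreover, $\chi_{\mathcal B}(\gamma)=1$ unless, during the lifetime of $\gamma$, some line or insertion of $\mathcal B$ lies within distance $Cm(\gamma)$ of $K(\gamma)$.

*Proof.* Let $\gamma$ be good, with lifetime $[u,v]$. If this is a proper arc, put $E_0=1$. Otherwise take $u=0$, $v=\beta$, and let $E_0$ witness the neutrality of $s_\gamma(0)$.

Let $E(t)$ be the time-ordered product of the insertions of $\gamma$ in $[u,t]$, multiplied on the right by $E_0$. All these operators are supported within distance $\kappa|K(\gamma)|$ of $K(\gamma)$. The operator $G=E_0^\dagger E(v)$ has empty syndrome. By Definition 1,

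$$G=\zeta_\gamma\prod_{f\in F_\gamma}g_f,$$

where $\zeta_\gamma$ is a phase and $F_\gamma$ is anchored within distance $Cm(\gamma)$ of $K(\gamma)$.

Let $h'$ be a history compatible with $\gamma$, with violated checks $S'(t)$. By cyclicity, we may begin the trace $c(h'\cup\gamma)$ just before time $u$. The projector there is $E_0P_{S'(u)}E_0^\dagger$.

Move $E_0$ forward through the insertions in $[u,v]$. It absorbs each insertion of $\gamma$. It passes an insertion $(p,t)$ of $h'$ at the cost of the sign $\langle p,E(t)\rangle$. At time $v$ it leaves the operator $G$. In the whole-circle case this uses cyclicity to bring in $E_0^\dagger$. Finally, $G$ acts on the range of $P_{S'(v)}$ as a scalar. Thus

$$c(h'\cup\gamma)=\zeta_\gamma\,\chi_{h'}(\gamma)\,c(h'),\qquad \chi_{h'}(\gamma)=(-1)^{|F_\gamma\cap S'(v)|}\prod_{\substack{(p,t)\in h'\\ t\in[u,v]}}\langle p,E(t)\rangle.$$

This sign has the stated locality, and it is multiplicative over the clusters of $h'$. Remove the clusters of $\mathcal G$ one at a time from $c(\mathcal B\cup\mathcal G)$, and in the same order from $c(\mathcal G)$. The two resulting products differ only by the factors $\chi_{\mathcal B}(\gamma)$ and by $c(\mathcal B)/c(\emptyset)$. This is (A7). ∎

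## Appendix B: Proof of Theorem 5

### B.1 The weak gap implies the strong gap

Assume (A5) and $\eta\le1$, and let $s\ne\emptyset$. Let $\mathcal S$ be the family of clusters with no insertions whose slices are the connected components of $s$. As in Lemma 10, $\mathcal Z_s$ is the integral of $w(h)$ over histories containing $\mathcal S$.

Write such a history as $\mathcal B\cup\mathcal G$, with $\mathcal B=\mathcal S\cup\mathcal B'$. Here $\mathcal B'$ consists of its bad clusters outside $\mathcal S$, and $\mathcal G$ of its good clusters outside $\mathcal S$. For fixed $\mathcal B$, define

$$\chi(\gamma)=\begin{cases}\chi_{\mathcal B}(\gamma)&\text{if $\gamma$ is good and compatible with $\mathcal B$},\\0&\text{otherwise}.\end{cases}$$

Let $O$ be the list of operators $B_p$ belonging to the insertions of $\mathcal B$, placed at their times. Equations (A1) and (A7) give

$$\int d\mathcal G\;w(\mathcal B\cup\mathcal G)=(-1)^{n(\mathcal B)}e^{-J|\mathcal B|}\,\frac{c(\mathcal B)}{2^k}\int dh'\,w_O(h')\prod_{\gamma\in h'}\chi(\gamma). \tag{B1}$$

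The last integral runs over *all* histories. The lines of $\mathcal B$ have been taken out of the code, and their energy appears as an explicit prefactor.

A good cluster with $\chi(\gamma)\ne1$ has a block within distance $Cm(\gamma)$ of a block of $\mathcal B$, in the same time interval. Put $m(\mathcal B)=\sum_{\gamma\in\mathcal B}m(\gamma)$. By Lemma 9 and (A4), for small $\delta$,

$$\int d\gamma\,a\,|\chi-1|\le b+2m(\mathcal B)\sum_{m\ge1}(Cm)^D\delta^m\le b+m(\mathcal B).$$

By Lemma 10, the modulus of (B1) is at most

$$\mathcal Z\,\epsilon^{n(\mathcal B)}\,e^{-|\mathcal B|}\,e^{b+m(\mathcal B)}.$$

We have $|\mathcal S|=\beta|s|$ and $m(\mathcal S)\le\beta|s|/\tau$. Each cluster of $\mathcal B'$ contributes at most $a\,e^m$, so by (A2) the integral over $\mathcal B'$ contributes at most $e^b$. Since $b\le q+1\le2\beta/\tau$ and $\tau\ge20$,

$$\mathcal Z_s\le\mathcal Z\exp\Big[-\beta|s|+\frac{\beta|s|}{\tau}+\frac{4\beta}{\tau}\Big]\le e^{-\frac34\beta|s|}\mathcal Z. \tag{B2}$$

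### B.2 Continuity

Define

$$\Delta(J)=\min_{s\ne\emptyset,\ Q_s\ne0}\ \frac1{\beta|s|}\ln\frac{\mathcal Z}{\mathcal Z_s}.$$

The system is finite, so $\Delta$ is continuous on $[1,\infty)$. As $J\to\infty$, every $\mathcal Z_s$ with $s\ne\emptyset$ tends to zero, while $\mathcal Z$ stays bounded away from zero. Hence $\Delta(J)\to\infty$.

By (B2), $\Delta$ takes no value in $[\frac12,\frac34)$. It follows that $\Delta(1)\ge\frac34$, which is Theorem 5. ∎

## Appendix C: Proof of Theorem 6

We now set $J=1$. We may assume $\eta\le1$, so that Theorem 5 gives (A5).

### C.1 Unstable syndromes have large covers

The next lemma adapts a counting argument for minimum-weight decoding [9, 23, 24].

**Lemma 12.** If $s$ is unstable, there is a connected set $U$ with $|U|\ge\ell_1$ and $|K_s\cap U|\ge|U|/3$.

*Proof.* Let $p$ violate Definition 3, and put $s'=s+\sigma(p)$. Let $K_p$ be the 1-neighborhood of the connected set supporting $p$. Then $K_p$ covers $\sigma(p)$, and $|K_p|\le\ell_1/6$.

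Up to a phase, $R(s')pR(s)$ is a product over the components $U$ of $K_s\cup K_{s'}\cup K_p$. The factor belonging to $U$ has empty syndrome and is supported within distance $\kappa|U|$ of $U$. If $|U|<\ell_1$, this factor is a product of checks by Definition 1. Hence some component has $|U|\ge\ell_1$.

By (3), the set $(K_{s'}\setminus U)\cup\big((K_s\cup K_p)\cap U\big)$ covers $s'$. Minimality of $K_{s'}$ gives

$$|K_{s'}\cap U|\le|K_s\cap U|+|K_p|.$$

Therefore $|U|\le2|K_s\cap U|+2|K_p|\le2|K_s\cap U|+|U|/3$. ∎

For each unstable $s$, fix such a set $U$ and put $Y(s)=K_s\cap U$.

### C.2 Histories with a charged cluster

We have

$$\mathcal Z\operatorname{Tr}\rho(1-\Pi)=\int dh\,w(h)\,\mathbf 1[S(0)\text{ is unstable}].$$

The weights need not be positive, so we partition the histories instead of using a union bound.

By inclusion-exclusion, the indicator that $h$ contains a charged cluster is $-\sum_{\mathcal F}(-1)^{\#\mathcal F}$, summed over the nonempty families $\mathcal F\subset h$ of charged clusters. Lemma 10 with $\chi=1$, together with (A2) and (A4), bounds the contribution of these histories by

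$$\mathcal Z(e^\eta-1)\le2\eta\,\mathcal Z. \tag{C1}$$

### C.3 Histories without a charged cluster

Let $h$ have no charged cluster, and let $s=S(0)$ be unstable. Put $Y=Y(s)$. Start with $K$ equal to the union of the components of $K_s$ that meet $Y$, and with $\mathcal F$ empty. Repeat the following two steps until neither changes anything.

1. Add to $\mathcal F$ every cluster of $h$ whose slice at time 0 has an anchor in $K$.
2. Add to $K$ every component of $K_s$ that contains an anchor of $s_{\mathcal F}(0)$.

At the end, the checks of $s$ anchored in $K$ are exactly $s_{\mathcal F}(0)$.

Fix a triple $(Y,K,\mathcal F)$ that can arise in this way. A history without charged clusters produces this triple exactly when it contains $\mathcal F$ and $s=S(0)$ satisfies three conditions:

- $s$ is unstable and $Y(s)=Y$;
- $K$ is a union of components of $K_s$;
- the checks of $s$ anchored in $K$ are $s_{\mathcal F}(0)$.

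These conditions define a set $\Gamma$ of syndromes. Apply Lemma 10 with this $\Gamma$, and with $\chi$ the indicator of not being charged. By (A4), the triple contributes at most $\mathcal Z e^\eta a(\mathcal F)$ in modulus.

It remains to sum over triples. No cluster of $\mathcal F$ is charged, so by (3) the set $(K_s\setminus K)\cup\bigcup_{\gamma\in\mathcal F}K(\gamma)$ covers $s$. Minimality of $K_s$ gives

$$|Y|\le|K|\le m(\mathcal F).$$

Identify $Y$ and $K$ with sets of blocks in the first time interval, and put

$$W=K\cup\bigcup_{\gamma\in\mathcal F}A(\gamma).$$

By construction, $W$ contains $Y$ and every component of $W$ meets $Y$. Its size $w$ satisfies $|Y|\le w\le2m(\mathcal F)$.

Given $Y$ and $w$, there are at most $C^w$ choices of $W$ and of $K\subset W$. Given $W$, we have $1\le\delta^{w/4}\delta^{-m(\mathcal F)/2}$. Lemma 9 and (A2) then bound the integral of $a(\mathcal F)$ by

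$$\delta^{w/4}\exp\Big[w\sum_{m\ge1}\delta^{m/2}\Big]\le\big(e\,\delta^{1/4}\big)^w.$$

For small $\delta$, the sum over $w\ge|Y|$ is therefore at most $(C\delta^{1/4})^{|Y|}$.

By Lemma 12, $Y$ is a subset of a connected set of some size $u\ge\ell_1$, with $|Y|\ge u/3$. There are at most $|\Lambda|C^u$ such pairs of sets for each $u$. The histories without a charged cluster thus contribute at most

$$\mathcal Ze^\eta|\Lambda|\sum_{u\ge\ell_1}\big(C\delta^{1/12}\big)^u\le\mathcal Ze^\eta|\Lambda|e^{-\ell_1}\le3\eta\,\mathcal Z, \tag{C2}$$

again for small $\delta$. Adding (C1) and (C2) proves Theorem 6. ∎

## References

[1] A. Yu. Kitaev, Fault-tolerant quantum computation by anyons, Ann. Phys. **303**, 2 (2003).

[2] S. Bravyi, M. B. Hastings and S. Michalakis, Topological quantum order: stability under local perturbations, J. Math. Phys. **51**, 093512 (2010).

[3] I. Klich, On the stability of topological phases on a lattice, Ann. Phys. **325**, 2120 (2010).

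[4] S. Michalakis and J. P. Zwolak, Stability of frustration-free Hamiltonians, Commun. Math. Phys. **322**, 277 (2013).

[5] B. Nachtergaele, R. Sims and A. Young, Stability of the bulk gap for frustration-free topologically ordered quantum lattice systems, arXiv:2102.07209.

[6] C. Yin and A. Lucas, Low-density parity-check codes as stable phases of quantum matter, arXiv:2411.01002.

[7] W. De Roeck, V. Khemani, Y. Li, N. O'Dea and T. Rakovszky, LDPC stabilizer codes as gapped quantum phases: stability under graph-local perturbations, arXiv:2411.02384.

[8] P. Bonderson and C. Nayak, Quasi-topological phases of matter and topological protection, Phys. Rev. B **87**, 195451 (2013).

[9] E. Dennis, A. Kitaev, A. Landahl and J. Preskill, Topological quantum memory, J. Math. Phys. **43**, 4452 (2002).

[10] R. Alicki, M. Horodecki, P. Horodecki and R. Horodecki, On thermal stability of topological qubit in Kitaev's 4D model, Open Syst. Inf. Dyn. **17**, 1 (2010).

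[11] S. Chesi, D. Loss, S. Bravyi and B. M. Terhal, Thermodynamic stability criteria for a quantum memory based on stabilizer and subsystem codes, New J. Phys. **12**, 025013 (2010).

[12] B. J. Brown, D. Loss, J. K. Pachos, C. N. Self and J. R. Wootton, Quantum memories at finite temperature, Rev. Mod. Phys. **88**, 045005 (2016).

[13] T. Rakovszky, B. Placke, N. P. Breuckmann and V. Khemani, Bottlenecks in quantum channels and finite temperature phases of matter, arXiv:2412.09598.

[14] C. Yin and A. Lucas, Robust symmetry breaking in gapless quantum magnets, arXiv:2603.13212.

[15] C. Yin, F. M. Surace and A. Lucas, Theory of metastable states in many-body quantum systems, arXiv:2408.05261.

[16] S. Bravyi and J. Haah, Quantum self-correction in the 3D cubic code model, Phys. Rev. Lett. **111**, 200501 (2013).

[17] C. Borgs, R. Kotecký and D. Ueltschi, Low temperature phase diagrams for quantum perturbations of classical spin systems, Commun. Math. Phys. **181**, 409 (1996).

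[18] N. Datta, R. Fernández and J. Fröhlich, Low-temperature phase diagrams of quantum lattice systems. I, J. Stat. Phys. **84**, 455 (1996).

[19] J. Fröhlich and E. H. Lieb, Phase transitions in anisotropic lattice spin systems, Commun. Math. Phys. **60**, 233 (1978).

[20] B. M. Terhal and G. Burkard, Fault-tolerant quantum computation for local non-Markovian noise, Phys. Rev. A **71**, 012336 (2005).

[21] C.-F. Chen, M. J. Kastoryano and A. Gilyén, An efficient and exact noncommutative quantum Gibbs sampler, arXiv:2311.09207.

[22] B. Simon, *Trace Ideals and Their Applications*, 2nd ed. (American Mathematical Society, 2005).

[23] A. A. Kovalev and L. P. Pryadko, Fault tolerance of quantum low-density parity check codes with sublinear distance scaling, Phys. Rev. A **87**, 020304 (2013).

[24] D. Gottesman, Fault-tolerant quantum computation with constant overhead, Quantum Inf. Comput. **14**, 1338 (2014).
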